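\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\G}{\mathcal G}
\newcommand{\Mob}{\text{\rm M\"ob}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\im}{Im}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}
\title{Holomorphic realizations of bounded laminations on Riemann surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be any hyperbolic Riemann surface. We prove that straightening horizontal trajectories is a homeomorphism from the Bers space of bounded holomorphic quadratic differentials on $X$ onto the space of Thurston bounded measured laminations, with a universal comparison of norms. This carries the Hubbard--Masur theorem to differentials of infinite area, and in particular to the universal Teichm\"uller space. We then characterize the pairs of laminations that become the horizontal and vertical laminations of a bounded differential after a change of complex structure, and we show that the change is quasiconformal for uniformly filling bounded pairs. As an application, we extend Wolf's description of Thurston's boundary by harmonic maps to every hyperbolic Riemann surface.
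\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Hubbard and Masur \cite{HM} proved that on a closed Riemann surface of genus at least two, the horizontal foliation identifies holomorphic quadratic differentials with measured laminations. Gardiner and Masur \cite{GM} treated both foliations at once: a filling pair of laminations determines a complex structure and a differential. Both theorems have recently been extended to arbitrary hyperbolic Riemann surfaces, for differentials of finite area. After work of Strebel in the disk \cite{Str93}, \v Sari\'c \cite{Sar22,Sar24,Sar25} showed that an integrable differential is determined by its lamination, and that the laminations which occur are those represented by foliations of finite Dirichlet integral. Sagman and \v Sari\'c \cite{SS} proved the Gardiner--Masur theorem for this class. In infinite area, realization theorems are known for meromorphic differentials on closed surfaces \cite{AW,GW}.

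The Teichm\"uller theory of an infinite surface $X=\D/\Gamma$, however, is built on supremum norms. Let $\rho=2/(1-|z|^2)$ and let $d$ be the hyperbolic distance. For a holomorphic quadratic differential $q=\varphi\,dz^2$ and a measured lamination $\mu$, both lifted to $\D$, put
$$\|q\|=\sup_{\D}\rho^{-2}|\varphi|,\qquad \|\mu\|=\sup_{x\in\D}\mu\{g: d(x,g)\le 1\}.$$
Let $Q_b(X)$ and $ML_b(X)$ be the spaces on which these norms are finite. The Bers space $Q_b(X)$ is the local model for the quasiconformal Teichm\"uller space $T_{qc}(X)$, and parametrizes it by harmonic maps \cite{Wan,LT,Mar}. The space $ML_b(X)$ parametrizes $T_{qc}(X)$ by earthquakes \cite{Thu,MiS}, and its projectivization is Thurston's boundary \cite{BoS}. Our main result is that the map of Hubbard and Masur identifies these two spaces.

\begin{thm}\label{thm:main}
Let $X=\D/\Gamma$ be any hyperbolic Riemann surface. For $q\in Q_b(X)$, every regular horizontal trajectory of the lift of $q$ has two distinct endpoints on $S^1$, so the horizontal foliation straightens to a measured lamination $\mu_q$. The map
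$$Q_b(X)\to ML_b(X),\qquad q\mapsto\mu_q,$$
is a homeomorphism from the norm topology to the uniform weak* topology. There is a universal constant $C$ such that
$$C^{-1}\|q\|^{1/2}\le\|\mu_q\|\le C\|q\|^{1/2}.$$
\end{thm}

For surfaces of finite type this is the Hubbard--Masur theorem, with an estimate independent of the surface. In general a bounded differential has infinite area; the lift of a non-zero differential from a closed surface to $\D$ is an example. The Dirichlet principle and the length-area method are therefore unavailable. Some growth condition is needed. On the upper half-plane, the differentials $(z^{-1}+c)^2dz^2$, $c\ge0$, all give the imaginary axis with weight $\pi$, once the trajectories with equal endpoints are discarded. Only $c=0$ is bounded.

\subsubsection*{Further results}
We prove a Gardiner--Masur theorem for the Bers space, with no a priori hypothesis on the laminations (Theorem \ref{thm:pairs}), and a criterion for the realization to be quasiconformal (Theorem \ref{thm:qc}). We also identify Thurston's boundary of $T_{qc}(X)$ with the sphere of harmonic map rays (Theorem \ref{thm:wolf}). These results are stated below. None of the realization theorems quoted above is used in the proofs.

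\subsubsection*{Overview of the proof of Theorem \ref{thm:main}}
A trajectory cuts the disk in two. The transverse distance from it, set equal to zero on one side, is subharmonic, and it is Lipschitz in the hyperbolic metric when $q$ is bounded. A maximum principle with mixed boundary conditions (Lemma \ref{lem:barrier}) bounds this function by a harmonic measure. This step is in the spirit of the work of Lehto--Virtanen \cite{LV} and Bagemihl--Seidel \cite{BaS} on normal functions. It gives the endpoints. It also shows that the trajectories which pass on the wrong side of a point, although their geodesics stay at distance $R$ from it, have measure $O(e^{-R})$. From this decay we deduce the norm comparison and the continuity of straightening. Surjectivity follows by approximation from finite laminations, for which we use harmonic maps to trees as in Wolf \cite{Wolf96}.

Two differentials with the same lamination give two maps to one tree, and the distance between these maps is a bounded subharmonic function. On the disk such a function need not be constant. We recenter at points where it is nearly maximal, as is done for harmonic quasi-isometries in \cite{BH}, and prove that the limiting differentials have no isolated zeros. Negative curvature then lets us recenter so that both limits vanish. At such places the distance is small, and injectivity follows.

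\subsection{Pairs of laminations}
Write $\nu_q=\mu_{-q}$ for the vertical lamination. A \emph{bounded realization} of a pair $(\mu,\nu)$ on $X$ is a triple $(f,Y,q)$, where $f:X\to Y$ is an orientation preserving homeomorphism onto a hyperbolic Riemann surface whose lift extends to a homeomorphism $\phi$ of $S^1$, and $q\in Q_b(Y)$ is a non-zero differential with $\phi_*\mu=\mu_q$ and $\phi_*\nu=\nu_q$.

\begin{defn}
Let $\mu,\nu$ be measured laminations on $X$, lifted to $\D$.
\begin{enumerate}
\item The pair \emph{fills} if $i(\mu,\gamma)+i(\nu,\gamma)>0$ for every complete geodesic $\gamma$ of $\D$.
\item It satisfies the \emph{end condition} if, whenever the leaves of one lamination ending at a point $\xi\in S^1$ have positive measure, the other lamination has infinite intersection number with a geodesic ray ending at $\xi$.
\item Its \emph{grid size} $\gr(\mu,\nu)$ is the supremum of $\min\{\mu(\mathcal A),\nu(\mathcal B)\}$ over Borel sets $\mathcal A,\mathcal B$ of leaves such that every leaf in $\mathcal A$ crosses every leaf in $\mathcal B$.
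\end{enumerate}
\end{defn}

\begin{thm}\label{thm:pairs}
A pair of measured laminations on a hyperbolic Riemann surface has a bounded realization if and only if it fills, satisfies the end condition, and has finite grid size. The pair $(\phi,q)$ is unique up to a M\"obius transformation of the target disk, and
$$C^{-1}\|q\|^{1/2}\le\gr(\mu,\nu)\le4\|q\|^{1/2}$$
for a universal constant $C$.
\end{thm}

Finite grid size is a combinatorial form of the description of the Bers space by flat disks, due to Ani\'c--Markovi\'c--Mateljevi\'c \cite{AMM}. In contrast with \cite{SS}, the end condition cannot be omitted, even for bounded laminations. In the upper half-plane, take the imaginary axis with weight one, and the semicircles centered at $0$ with a finite measure of full support.

A key input in \cite{SS} is Strebel's lemma that distinct points of $S^1$ are at positive distance in the flat metric of an integrable differential. The corresponding statement for the Bers space is recorded as unknown in \cite[\S1]{SS}. It follows from the filling property.

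\begin{cor}\label{cor:distance}
Let $q\in Q_b(\D)$ be non-zero and let $d_q$ be the distance of the metric $|q|$. Then $\liminf_{x\to\xi,\,y\to\xi'}d_q(x,y)>0$ for all distinct $\xi,\xi'\in S^1$.
\end{cor}

\subsection{Quasiconformal realizations}
Sagman and \v Sari\'c also ask for a criterion deciding when a realization is quasiconformal. Call a pair \emph{uniformly filling} if there are $R,c>0$ such that $i(\mu,\gamma)+i(\nu,\gamma)\ge c$ for every geodesic segment $\gamma$ of length $R$. A condition of this kind was used by Merlin--Schlenker \cite{MeS} for bending laminations.

\begin{thm}\label{thm:qc}
Let $\mu,\nu\in ML_b(X)$. The following are equivalent.
\begin{enumerate}
\item The pair $(\mu,\nu)$ is uniformly filling.
\item It has a bounded realization with $f$ quasiconformal, and for some $R>0$,
$$\inf_{x\in\D}(\mu+\nu)\{g:d(x,g)\le R\}>0.$$
\end{enumerate}
\end{thm}

This gives an exact criterion for bounded pairs whose mass is locally bounded below. It does not address pairs whose mass decays at infinity.

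\subsection{Harmonic maps and Thurston's boundary}
By Wan \cite{Wan}, for each $q\in Q_b(X)$ there is a quasiconformal harmonic diffeomorphism $f_q$ of $\D$ with Hopf differential $-q/4$, unique up to post-composition with a M\"obius transformation. By Li--Tam \cite{LT} and Markovi\'c \cite{Mar}, the map $q\mapsto[f_q]$ is a bijection onto $T_{qc}(X)$. Let $\mathbf L_q$ be the pullback of the Liouville measure by the boundary map of $f_q$. We normalize the Liouville measure so that the geodesics crossing a segment have measure equal to its length. Following Bonahon--\v Sari\'c \cite{BoS}, a sequence $[f_{q_n}]$ tends to the point $[\mu]$ of Thurston's boundary if $\epsilon_n\mathbf L_{q_n}\to\mu$ in the uniform weak* topology for some positive $\epsilon_n\to0$.

\begin{thm}\label{thm:wolf}
Let $X$ be any hyperbolic Riemann surface. As $\|q\|\to\infty$ in $Q_b(X)$,
$$\|q\|^{-1/2}(\mathbf L_q-\mu_q)\to0$$
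in the uniform weak* topology. If $\|p\|=1$, then $[f_{q_n}]$ tends to $[\mu_p]$ if and only if $\|q_n\|\to\infty$ and $q_n/\|q_n\|\to p$ in norm. In particular, every ray $\lambda\mapsto[f_{\lambda p}]$ converges in Thurston's boundary, and every boundary point is the limit of exactly one ray.
\end{thm}

For closed surfaces this is Wolf's theorem \cite{Wolf89}, and for punctured surfaces it is due to Sakai \cite{Sak}. Teichm\"uller rays in the universal Teichm\"uller space behave differently. Their limits need not be the laminations of their differentials \cite{HS}, and for non-integrable differentials a limit need not exist \cite{DH}.

\section{Preliminaries}

We identify objects on $X=\D/\Gamma$ with their $\Gamma$-invariant lifts. The group of conformal automorphisms of $\D$ is denoted by $\Mob$.

\subsection{Bounded laminations}
Let $\G$ be the space of unoriented complete geodesics of $\D$. Let $\G(x,R)$ be the compact set of those within distance $R$ of $x$, and $E_\xi$ the set of those ending at $\xi\in S^1$. For disjoint arcs $I,J\subset S^1$, the \emph{box} $I\times J$ is the set of geodesics joining them. Two geodesics \emph{cross} if they meet transversely. A \emph{current} is a Radon measure on $\G$. It is a \emph{measured lamination} if no two geodesics in its support, called leaves, cross. If $\gamma$ is a geodesic, an open ray or an open segment, then $i(\mu,\gamma)$ is the measure of the set of leaves crossing $\gamma$.

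The geodesics in a compact subset of $E_\xi$ all meet one unit ball, so
\begin{equation}\label{eq:fan}
\mu(E_\xi)\le\|\mu\|.
\end{equation}
If $\gamma$ is a ray ending at $\xi$ and $(\xi_-,\xi_+)$ is a short arc around $\xi$, then
\begin{equation}\label{eq:end}
i(\nu,\gamma)=\infty\iff\nu\big((\xi_-,\xi)\times(\xi,\xi_+)\big)=\infty,
\end{equation}
because the two sets of geodesics differ by a relatively compact set. Hence all three conditions of Theorem \ref{thm:pairs} are invariant under homeomorphisms of $S^1$.

Unless we say otherwise, currents converge in the weak* topology and differentials converge locally uniformly. Norm-bounded sequences of either kind have convergent subsequences. We often use that masses of compact sets are upper semicontinuous and masses of open sets are lower semicontinuous. The \emph{uniform weak* topology} is given by the seminorms $\sup_{A\in\Mob}|\int\chi\circ A\,d\alpha|$, $\chi\in C_c(\G)$, and is metrizable \cite{BoS}. Thus $\alpha_n-\beta_n\to0$ in this topology exactly when $A_n^*(\alpha_n-\beta_n)\to0$ for every sequence $A_n\in\Mob$. If $\chi\ge0$ and $\chi\ge1$ on $\G(0,1)$, its seminorm is comparable to $\|\cdot\|$ on positive measures.

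Let $\omega(x,I)$ be the harmonic measure of an arc $I\subset S^1$ seen from $x$. If $H$ is the half-plane with ideal boundary $I$, then
\begin{equation}\label{eq:omega}
\omega(x,I)=\tfrac2\pi\arctan e^{-d(x,H)}\qquad(x\notin H).
\end{equation}

\subsection{Quadratic differentials and heights}
Let $q=\varphi\,dz^2\not\equiv0$ be holomorphic on $\D$. We write natural parameters as $\zeta=s+it$, so that $q=d\zeta^2$. A \emph{flat rectangle} is a region that a natural parameter maps bijectively onto a rectangle with sides parallel to the axes. By a \emph{trajectory} we always mean a regular one, that is, a maximal horizontal arc which does not tend to a zero. This excludes only countably many maximal horizontal arcs. Vertical trajectories are the trajectories of $-q$. We use three standard consequences of Teichm\"uller's lemma, or equivalently of the fact that zeros have negative index (see \cite[\S\S14--15]{Str}).
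\begin{enumerate}
\item[(T1)] A trajectory is a properly embedded line.
\item[(T2)] A trajectory meets an arc transverse to the horizontal foliation at most once. The same holds for a vertical arc passing through zeros.
\item[(T3)] If each of two horizontal trajectories meets each of two vertical trajectories, then the four bound a flat rectangle.
\end{enumerate}

The two components $U,U^*$ of the complement of a trajectory are its \emph{sides}. By (T2), length along vertical arcs defines a non-atomic Borel measure $m_q$ on the set of trajectories. We use the same symbol for the induced measure on the two-to-one cover consisting of all sides. Sides of distinct trajectories are nested, or disjoint, or have union $\D$. A \emph{chain} is a Borel family $\mathcal C$ of sides that is totally ordered by inclusion. By the Lindel\"of property it has a countable cofinal subfamily, so
\begin{equation}\label{eq:chain}
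m_q(\mathcal C)=\sup_{U\in\mathcal C}m_q\{V\in\mathcal C:V\subset U\}.
\end{equation}

The \emph{height} $h_q(x,y)$ is the measure of the set of trajectories separating $x$ from $y$. We put $h_0=0$. The height is at most $\int_\sigma|\im\sqrt q|$ for every path $\sigma$ from $x$ to $y$. In particular $h_q\le\|q\|^{1/2}d$.

Call a Borel family $\mathcal U$ of sides \emph{hereditary} if $V\subset U\in\mathcal U$ implies $V\in\mathcal U$. Call it \emph{complete} if, in addition, it contains exactly one side of almost every trajectory. Set $w_{\mathcal U}(z)=m_q\{U\in\mathcal U:z\in U\}$.

\begin{lem}\label{lem:sub}
Let $\mathcal U$ be hereditary and suppose that $w=w_{\mathcal U}$ is finite at one point. Then $|w(x)-w(y)|\le h_q(x,y)$ and $w$ is subharmonic. If $\mathcal U$ is complete, then $w=c+|t-t_0|$ with $c\ge0$ in each flat rectangle. In that case $-4w_z^2=\varphi$ almost everywhere, and
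\begin{equation}\label{eq:cacc}
|\varphi(z_0)|\le Cr^{-2}\sup_{|z-z_0|<r}w^2\qquad(0<r<1-|z_0|).
\end{equation}
\end{lem}

\begin{proof}
The first inequality is immediate. In a flat rectangle, the trajectories that miss the rectangle contribute a constant $c\ge0$. By heredity, the upper side of the trajectory at level $t$ belongs to $\mathcal U$ for $t$ above some $t_1$, and the lower side for $t$ below some $t_0$. Hence $w=c+(t-t_1)_++(t_0-t)_+$. This is subharmonic, and the zeros of $q$ are removable because $w$ is continuous. Completeness gives $t_0=t_1$. Then $|\nabla w|^2=|\varphi|$, and \eqref{eq:cacc} follows from Caccioppoli's inequality for $w$ and the mean value inequality for $|\varphi|$.
\end{proof}

The sides not containing $x$ form a complete family, whose function is $h_q(x,\cdot)$. For a side $U$, let $w_U$ be the function of the hereditary family $\{V:V\subset U\}$. It vanishes off $U$, it equals $h_q(x,\cdot)$ on $U$ for any $x$ on the trajectory bounding $U$, and it is not identically zero.

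\begin{lem}\label{lem:tree}
We have $h_q(x,y)=\inf_\sigma\int_\sigma|\im\sqrt q|$, over all paths from $x$ to $y$. In particular, the sets $\{h_q(x,\cdot)<c\}$ are connected. The metric quotient $T_q$ of $(\D,h_q)$ is an $\R$-tree, and $h_q(x,\cdot)$ is convex along vertical arcs, including those through zeros.
\end{lem}

\begin{proof}
Fix $x$. Both sides of the formula are locally Lipschitz in $y$, vanish at $x$, and depend only on $t$ in a flat rectangle. Let $y$ lie just beyond a trajectory $\ell$, as seen from $x$. A path from $x$ to $y$ must reach $\ell$ and then cross all trajectories between $\ell$ and $y$. So both functions have derivative $1$ across $\ell$ in the direction away from $x$. Their gradients agree almost everywhere, and the functions are equal.

Trajectories are disjoint, so they realize at most one of the three partitions of four points into pairs. This gives the four-point condition, and a connected metric space satisfying that condition is an $\R$-tree. Vertical arcs map isometrically into $T_q$ by (T2), which gives the convexity.
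\end{proof}

\subsection{Convergence of heights}
For differentials of bounded area, convergence of heights is classical (see \cite[\S24]{Str}). We need a version without an area bound.

\begin{prop}\label{prop:heights}
If $q_n\to q$, then $h_{q_n}\to h_q$ locally uniformly on $\D\times\D$.
\end{prop}

\begin{proof}
The heights are locally equi-Lipschitz, and the case $q=0$ is trivial. Fix $x$ and suppose that $v_n=h_{q_n}(x,\cdot)$ converges to $v$ along a subsequence. We must show that $v=h_q(x,\cdot)$. The Riesz masses of the subharmonic functions $v_n$ are locally bounded, so integration by parts gives $\nabla v_n\to\nabla v$ in $L^2_{\rm loc}$. Thus $-4v_z^2=\varphi$. In natural parameters of $q$, this says that $v$ depends only on $t$ and that $|v_t|=1$ almost everywhere. It remains to determine the sign. For that it suffices to prove that $v(\ell)\le v(y)$ whenever a trajectory $\ell$ of $q$ separates $x$ from $y$.

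Fix $c>v(y)$ and $\max\{|x|,|y|\}<r<r'<1$. Let $M$ bound all the $v_n$ on $\{|z|\le r\}$. For large $n$, Lemma \ref{lem:tree} gives a simple polygonal arc from $x$ to $y$ in $\{v_n<c\}$, which we take transverse to the circles of radii $r$ and $r'$. Each excursion $\sigma$ of this arc into $\{|z|>r\}$ bounds, together with an arc $\beta$ of $\{|z|=r\}$, a Jordan domain $\Omega\subset\{r<|z|<1\}$. By the maximum principle,
$$v_n\le c+M\frac{\log|z|}{\log r}\quad\text{on }\overline\Omega.$$
Consider the component of $\Omega\cap\{|z|<r'\}$ adjacent to $\beta$. The rest of its boundary is a path joining the ends of $\sigma$, made of pieces of $\sigma$ and of $\overline\Omega\cap\{|z|=r'\}$. Replace each $\sigma$ by this path. We obtain a path from $x$ to $y$ in $\{|z|\le r'\}$ on which $v_n\le c+M\log r'/\log r$. It meets $\ell$. Now let $n\to\infty$, then $r'\to1$, and finally $c\to v(y)$.
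\end{proof}

\section{Straightening and the necessity of boundedness}

\subsection{A maximum principle}
Lipschitz constants now refer to the hyperbolic metric.

\begin{lem}\label{lem:barrier}
Let $I\subsetneq S^1$ be a closed arc and let $P=\{x\in\D:\omega(x,I)\le1/2\}$. Let $w\ge0$ be $L$-Lipschitz on $P$, subharmonic in its interior, and zero near every point of $S^1\setminus I$. Then
$$w\le\pi L\,\omega(\cdot,I)\quad\text{on }P.$$
If $I$ is a single point, so that $P=\D$, then $w\equiv0$.
\end{lem}

\begin{proof}
By enlarging $I$ slightly and passing to the limit afterwards, we may assume that $I$ is non-degenerate and that $w$ has compact support in $P$. Map $\D$ to the strip $\{a+ib:|b|<\pi/2\}$ so that $P=\{b\ge0\}$. The hyperbolic density is $1/\cos b$, and $\pi\omega(\cdot,I)=\pi/2-b$. Let $L'>L$. If $w-L'(\pi/2-b)$ is positive somewhere, then it attains a positive maximum on $P$. The maximum is not on $\{b=0\}$, because there the function strictly increases with $b$. It is not interior either, because the function is subharmonic and is negative outside a compact set.
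\end{proof}

\subsection{Ends of trajectories}
In the rest of this section $q\in Q_b(\D)$ is non-zero and $L=\|q\|^{1/2}$. For integrable differentials the next result is due to Marden--Strebel \cite{MS}.

\begin{thm}\label{thm:ends}
Every trajectory of $q$ has two distinct endpoints on $S^1$.
\end{thm}

\begin{proof}
Suppose that a ray of a trajectory $\ell$ does not converge. It tends to $S^1$ by (T1), so its argument does not converge. Hence there are a closed sector $S$ with vertex $0$ and angle less than $\pi$, and subarcs $\sigma_n\subset S$ of $\ell$ that join the two radii of $S$ and tend to $S^1$. Let $J$ be the open arc of $S^1$ bounding $S$, and let $I=S^1\setminus J$. The half-plane $P$ of Lemma \ref{lem:barrier} lies in $S$.

Put $w=h_q(x,\cdot)$ with $x\in\ell$. Let $w_n$ equal $w$ on the component of $S\setminus\sigma_n$ containing $0$, and zero on the rest of $S$. Since $w=0$ on $\sigma_n$, Lemma \ref{lem:barrier} applies to $w_n$. Letting $n\to\infty$ gives $w\le\pi L\omega(\cdot,I)$ on $P$. Thus $w=O(1-|z|)$ near each point of $J$, and $\varphi$ is bounded there by \eqref{eq:cacc}. By the theorems of Fatou and F.~and M.~Riesz, $\varphi$ has a non-zero non-tangential limit $a$ at some $\xi\in J$. Choose a Euclidean segment ending non-tangentially at $\xi$ whose direction is not horizontal for $a\,dz^2$. A terminal part of this segment is transverse to the foliation, and it meets $\sigma_n$ for all large $n$. This contradicts (T2).

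If both ends of $\ell$ converged to one point $\xi$, then one side $U$ would accumulate on $S^1$ only at $\xi$. Lemma \ref{lem:barrier} would give $w_U\equiv0$, which is false.
\end{proof}

Let $g(\ell)$ be the geodesic with the same endpoints as $\ell$, and define $\mu_q=g_*m_q$ and $\mu_0=0$. The map $g$ is Borel, since endpoints vary monotonically along vertical arcs. No two of the geodesics $g(\ell)$ cross. We will see in Theorem \ref{thm:norms} that $\mu_q$ is locally finite, so it is a measured lamination. For a side $U$, let $I(U)=\overline U\cap S^1$, and let $H(U)$ be the open half-plane with ideal boundary $I(U)$.

\subsection{Comparison of norms}
Define
$$D=\sup\{w_U(x):U\text{ a side},\ x\notin H(U)\}.$$
Lemma \ref{lem:barrier} gives $D\le\pi L/2$.

\begin{prop}\label{prop:decay}
Let $x\in\D$, let $R\ge0$, and let $I$ be a closed arc with $\omega(x,I)\le1/2$. Then
\begin{align}
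m_q\{U\ni x:I(U)\subset I\}&\le2D\,\omega(x,I)\le\pi L\,\omega(x,I),\label{eq:tight}\\
m_q\{U\ni x:d(x,H(U))>R\}&\le\tfrac4\pi D\arctan e^{-R}\le2Le^{-R}.\label{eq:decay}
\end{align}
\end{prop}

\begin{proof}
Off $H(U)$, the function $w_U$ is at most $D$, and it vanishes near $S^1\setminus I(U)$. The maximum principle for bounded subharmonic functions gives $w_U\le2D\omega(\cdot,I(U))$ there. In each of the two families, any two sides meet at $x$, and their arcs do not cover $S^1$. So each family is a chain, and by \eqref{eq:chain} its measure is at most the supremum of $w_U(x)$ over its members. For \eqref{eq:decay} we also use \eqref{eq:omega}.
\end{proof}

\begin{thm}\label{thm:norms}
There is a universal $C$ such that $C^{-1}\|q\|^{1/2}\le\|\mu_q\|\le C\|q\|^{1/2}$.
\end{thm}

\begin{proof}
Let $x,y\in\D$. Apply \eqref{eq:decay} with $R=0$ at both points. Outside a set of trajectories of measure at most $2D$, each of $x,y$ lies in $\overline{H(U)}$ for the side $U$ that contains it. Hence
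\begin{equation}\label{eq:compare}
i(\mu_q,(x,y))-2D\le h_q(x,y)\le\mu_q\{g:g\cap[x,y]\neq\emptyset\}+2D.
\end{equation}
In particular $i(\mu_q,(x,y))\le(d(x,y)+\pi)L$. By compactness, every geodesic in $\G(0,1)$ crosses one of finitely many fixed segments. By M\"obius invariance, $\|\mu_q\|\le CL$.

For the converse, let $x\notin H(U)$. A side $V\subset U$ containing $x$ either has its geodesic in $\G(x,1)$ or satisfies $d(x,H(V))>1$. Since $\frac4\pi\arctan e^{-1}<\frac12$, \eqref{eq:decay} gives $w_U(x)\le\|\mu_q\|+D/2$. As $D$ is finite, it follows that $D\le2\|\mu_q\|$. By \eqref{eq:compare}, $h_q(0,y)\le5\|\mu_q\|$ whenever $d(0,y)\le1$. So $|\varphi(0)|\le C\|\mu_q\|^2$ by \eqref{eq:cacc}, and M\"obius invariance finishes the proof.
\end{proof}

\subsection{Continuity of straightening}\label{sec:walls}
We state the next step in a form that will also apply to harmonic diffeomorphisms. A \emph{wall system} is a measure $m$ on a family of cross-cuts of $\D$, each with two distinct endpoints, such that those through any given point form a null set. Taking endpoints gives a current $\alpha$, and the measure of the walls separating two points gives a pseudo-distance $\delta$. Both are well defined and locally finite in our two examples. We call the system \emph{$L$-tight} if
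$$m\{U\ni x:I(U)\subset I\}\le\pi L\,\omega(x,I)$$
for all $x$ and all closed arcs $I$ with $\omega(x,I)\le1/2$. By \eqref{eq:tight}, the trajectories of $q$ form a $\|q\|^{1/2}$-tight system, with $\alpha=\mu_q$ and $\delta=h_q$.

\begin{prop}\label{prop:walls}
Let $(\alpha_n,\delta_n)$ and $(\alpha,\delta)$ come from $L$-tight wall systems. If $\delta_n\to\delta$ pointwise, then $\alpha_n\to\alpha$.
\end{prop}

\begin{proof}
Let $J_1,\dots,J_4$ be disjoint non-degenerate closed arcs in cyclic order. Let $K$ be the open gap between $J_2$ and $J_3$, and $K'$ the one between $J_4$ and $J_1$. Put
$$B^-=K\times K',\qquad B^+=(J_2\cup K\cup J_3)\times(J_4\cup K'\cup J_1).$$
Given a small $\epsilon>0$, choose $x_j$ with $\omega(x_j,J_j)\ge1-\epsilon$, and consider
$$\Delta=\tfrac12\big(\delta(x_1,x_3)+\delta(x_2,x_4)-\delta(x_1,x_2)-\delta(x_3,x_4)\big).$$
A wall contributes $1$ to $\Delta$ if it separates $\{x_1,x_2\}$ from $\{x_3,x_4\}$, contributes $-1$ if it separates $\{x_1,x_3\}$ from $\{x_2,x_4\}$, and contributes $0$ otherwise. Outside a set of walls of measure at most $4\pi L\epsilon$, the side containing $x_j$ has an arc meeting $J_j$, for every $j$. Such a wall never contributes $-1$. It contributes $1$ if its geodesic is in $B^-$, and only if its geodesic is in $B^+$. Therefore
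\begin{equation}\label{eq:box}
\alpha(B^-)-8\pi L\epsilon\le\Delta\le\alpha(B^+)+4\pi L\epsilon.
\end{equation}
The same holds for $(\alpha_n,\delta_n)$, with the same points $x_j$. Letting $n\to\infty$ and then $\epsilon\to0$, we obtain
$$\limsup\alpha_n(B^-)\le\alpha(B^+),\qquad\liminf\alpha_n(B^+)\ge\alpha(B^-).$$
Let $B$ be a relatively compact box with $\alpha(\partial B)=0$. Taking short arcs $J_j$ just outside, and then just inside, the two arcs of $B$ shows that $\alpha_n(B)\to\alpha(B)$. This implies weak* convergence.
\end{proof}

Together with Proposition \ref{prop:heights}, this gives the following.

\begin{cor}\label{cor:cont}
If $q_n\to q$ and $\sup\|q_n\|<\infty$, then $\mu_{q_n}\to\mu_q$.
\end{cor}

\section{Sufficiency of boundedness}

Call a lamination \emph{realizable} if it equals $\mu_q$ for some $q\in Q_b(\D)$.

\begin{lem}\label{lem:closed}
The limit of a norm-bounded sequence of realizable laminations is realizable.
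\end{lem}

\begin{proof}
The differentials are norm-bounded by Theorem \ref{thm:norms}. Apply Corollary \ref{cor:cont} to a convergent subsequence.
\end{proof}

\subsection{Finite laminations}
Given finitely many geodesics, we can \emph{separate their endpoints} as follows. Intersect each one with the circle $|z|=r$, project the two points radially to $S^1$, and join them. For $r$ near $1$ the new geodesics are close to the old ones, all their endpoints are distinct, and two of them cross exactly when the old ones did.

We use the following facts from Gromov--Schoen \cite{GS} and Korevaar--Schoen \cite{KS}. Let $T$ be a finite metric tree and $b:S^1\to T$ a Lipschitz map. There is a map $u:\D\to T$ of finite energy that minimizes energy among maps with trace $b$. It is locally Lipschitz, its Hopf differential is holomorphic, and $d_T(u,p)$ is subharmonic for every $p\in T$.

\begin{prop}\label{prop:finite}
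Every lamination $\sum_{j=1}^Na_j\delta_{g_j}$ with finitely many leaves is realizable.
\end{prop}

\begin{proof}
Separate the endpoints. Then replace each $g_j$ by a thin band of disjoint geodesics $g_{j,t}$, $0\le t\le a_j$, whose two endpoints move at a constant non-zero speed. The laminations $\mu=\sum_j\int_0^{a_j}\delta_{g_{j,t}}dt$ obtained in this way approximate the given one and have norm at most $\sum a_j$. By Lemma \ref{lem:closed} it suffices to realize $\mu$.

The dual tree $T$ of $\mu$ has an edge $[0,a_j]$ for each band and a vertex for each complementary region. The collapsing map $b:S^1\to T$ is Lipschitz. If $p$ is interior to an edge, then $b^{-1}(p)$ consists of the two endpoints of the corresponding leaf $g_p$. Let $u$ be the minimizer with trace $b$. For every $p\in T$, the function $d_T(u,p)$ is at most the Poisson integral of $d_T(b,p)$. Taking $p=b(\xi)$ shows that $u$ extends continuously to $\overline\D$ by $b$.

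Let $q$ be $-4$ times the Hopf differential of $u$. It is integrable, and therefore bounded by the mean value inequality. Over an open edge, $u$ is a real harmonic function and $q=-4u_z^2dz^2$. In particular $q\not\equiv0$. The derivative of $u$ vanishes almost everywhere on the preimage of the vertices, so this preimage has area zero. Thus almost every trajectory lies in a level set $u^{-1}(p)$ with $p$ a regular value interior to an edge.

Such a level set is non-empty, and its components are trajectories. By Theorem \ref{thm:ends}, each component joins the two points of $b^{-1}(p)$. Two components would bound a Jordan domain on whose boundary $d_T(u,p)=0$, and then $u$ would be constant on that domain. So $u^{-1}(p)$ is a single trajectory, which straightens to $g_p$. Since $u$ is locally the imaginary part of a natural parameter, it carries $m_q$ to the length measure of $T$. Hence $\mu_q=\mu$.
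\end{proof}

\subsection{General laminations}
Call a set of leaves of $\mu$ \emph{convex} if it contains every leaf that separates two of its members.

\begin{lem}\label{lem:discrete}
For every measured lamination $\mu$ there are laminations $\mu_n\to\mu$, each supported on finitely many leaves of $\mu$, such that $\mu_n(\mathcal A)\le\mu(\mathcal A)+1/n$ for every convex Borel set $\mathcal A$ of leaves.
\end{lem}

\begin{proof}
Fix a metric on $\G$. Partition the leaves in $\G(0,n)$ into Borel sets $\mathcal E_1,\dots,\mathcal E_N$ of diameter less than $1/n$, such that all leaves in $\overline{\mathcal E_j}$ cross one segment. Regard $\mu|_{\mathcal E_j}$ as a measure on that segment, and put $\tau=1/(nN)$. For each integer $k\ge1$ with $k\tau\le\mu(\mathcal E_j)$, place mass $\tau$ on the first leaf at which the distribution function reaches $k\tau$. This changes the mass of each subinterval of the segment by at most $\tau$. A convex set meets the leaves crossing the segment in an interval, so the sum over $j$ has the required properties.
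\end{proof}

\begin{thm}\label{thm:onto}
Every $\mu\in ML_b(\D)$ is realizable.
\end{thm}

\begin{proof}
The leaves meeting a ball form a convex set, so $\|\mu_n\|\le\|\mu\|+1$ in Lemma \ref{lem:discrete}. Apply Proposition \ref{prop:finite} and Lemma \ref{lem:closed}.
\end{proof}

\section{Uniqueness}

\subsection{Matching trajectories}
Straightening is not injective over an atom, so we first pair off the trajectories of two differentials with the same lamination.

\begin{lem}\label{lem:match}
Let $q,q'\in Q_b(\D)$ be non-zero, and let $\phi$ be a homeomorphism of $S^1$ with $\phi_*\mu_q=\mu_{q'}$. There is a measure preserving bijection $U\mapsto U'$ between full measure sets of sides of $q$ and of $q'$, which preserves inclusion, commutes with $U\mapsto U^*$, and satisfies $I(U')=\phi(I(U))$.
\end{lem}

\begin{proof}
Sides with nested arcs are nested, because they meet and do not cover $\D$. Label a side $U$ by $(I(U),\tau(U))$, where
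$$\tau(U)=m_q\{V\subset U:I(V)=I(U)\}.$$
If two distinct trajectories have the same endpoints, then by Theorem \ref{thm:ends} so do all trajectories in the region between them, and these have positive measure. Hence the label determines the side. The labels also determine inclusion. If $g$ is the geodesic of $U$, then $\tau(U^*)=\mu_q(\{g\})-\tau(U)$. Thus $\tau=0$ off the atoms. Over an atom $g$, \eqref{eq:chain} applied to the sides and to their opposites shows that $\tau$ is distributed by Lebesgue measure on $[0,\mu_q(\{g\})]$. So the distribution of the labels depends only on $\mu_q$. We match the sides whose labels correspond under $\phi$.
\end{proof}

\subsection{Proof of uniqueness}

\begin{thm}\label{thm:inj}
If $q,q'\in Q_b(\D)$ and $\mu_q=\mu_{q'}$, then $q=q'$.
\end{thm}

\begin{proof}
By Theorem \ref{thm:norms} we may assume that both differentials are non-zero. Let $\mu$ be their lamination and $L^2=\max\{\|q\|,\|q'\|\}$. Apply Lemma \ref{lem:match} with $\phi$ the identity, and define
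$$W(x)=\{U:x\in U,\ x\notin U'\},\qquad F(x)=m_q(W(x)).$$
Geometrically, $F$ is the distance between the two projections to the dual tree. The family $W(x)$ is a chain, since two of its members meet at $x$ and their partners both omit $x$. The function $F$ is $2L$-Lipschitz. If the geodesic of $U\in W(x)$ is not in $\G(x,R)$, then $d(x,H(U))>R$ or $d(x,H((U')^*))>R$. Applying \eqref{eq:decay} to $q$ and to $q'$ gives
\begin{equation}\label{eq:F}
F(x)\le\mu(\G(x,R))+4Le^{-R}.
\end{equation}
So $M=\sup F$ is finite. If $M=0$, then for each $x$ and almost every $U$ we have $x\in U$ exactly when $x\in U'$. Then $h_q=h_{q'}$, and $q=q'$ by Lemma \ref{lem:sub}. Suppose that $M>0$.

\medskip\noindent{\bf Step 1. The function $F$ is subharmonic.}
If $V\in W(x)$, then splitting the chain $W(x)$ at $V$ gives
\begin{equation}\label{eq:split}
F(x)=w_V(x)+w_{(V')^*}(x),
\end{equation}
where the second term is formed with $q'$. Suppose that $F(x_0)>0$. By \eqref{eq:chain}, each term at $x_0$ is less than $F(x_0)/3$ only for a set of $V\in W(x_0)$ of measure at most $F(x_0)/3$. So we can choose $V$ for which both terms are at least $F(x_0)/3$. On the open ball of radius $F(x_0)/(3L)$ about $x_0$ both terms stay positive. Hence $V\in W(x)$ and \eqref{eq:split} holds throughout this ball. Thus $F$ is subharmonic where it is positive, and therefore everywhere.

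\medskip\noindent{\bf Step 2. Limits along maximizing sequences have no isolated zeros.}
Let $\mathcal K$ be the set of limits $(p,p')$ of sequences $(A_n^*q,A_n^*q')$ with $A_n\in\Mob$ and $F(A_n0)\to M$. For such a sequence $F\circ A_n\to M$ locally uniformly, by the Arzel\`a--Ascoli theorem and the strong maximum principle. It follows that $\mathcal K$ is non-empty, compact and $\Mob$-invariant. We claim that if $(p,p')\in\mathcal K$ and $p(0)=0$, then $p\equiv0$. The same then holds for $p'$ by symmetry.

Let $B$ be the closed ball of radius $M/(4L)$ about $0$. For large $n$, \eqref{eq:split} writes $F\circ A_n=v_n+v_n'$ on $B$. After passing to a subsequence, the two terms converge uniformly to subharmonic functions with sum $M$. So $v=\lim v_n$ is harmonic inside $B$. In the tree of $A_n^*q$, the function $v_n$ is the distance to a point, and the image of $B$ is a compact subtree. Projecting the point to this subtree gives
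$$v_n=c_n+h_{A_n^*q}(y_n,\cdot)\quad\text{on }B,$$
for some $y_n\in B$ and $c_n\in[0,M]$. By Proposition \ref{prop:heights}, $v=c+h_p(y,\cdot)$ on $B$ for some $y$ and $c$.

Suppose that $p(0)=0$ and $p\not\equiv0$. Since $p=-4v_z^2dz^2$, the function $v$ is non-constant and has a critical point at $0$. At least two curves of steepest descent of $v$ leave $0$, and they are vertical for $p$. Their union is a vertical arc along which $v$ has a strict maximum at $0$. This contradicts the convexity in Lemma \ref{lem:tree}, and proves the claim.

\medskip\noindent{\bf Step 3. Conclusion.}
Choose $(p,p')\in\mathcal K$, with $p=\psi\,dz^2$, that minimizes $|\psi(0)|$. By invariance of $\mathcal K$, the function $\rho^{-2}|\psi|$ has a minimum at $0$. Away from the zeros of $\psi$, its logarithm has Laplacian $-2\rho^2<0$. Hence $\psi(0)=0$, and $p\equiv0$ by Step 2. Repeat the argument for $p'$ in the compact invariant set $\mathcal K\cap\{p=0\}$. We find that $(0,0)\in\mathcal K$. For a corresponding sequence $A_n$, Corollary \ref{cor:cont} gives $A_n^*\mu\to0$. Evaluating \eqref{eq:F} at $A_n0$ gives $M\le4Le^{-R}$ for every $R$, a contradiction.
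\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorems \ref{thm:ends}, \ref{thm:norms}, \ref{thm:onto} and \ref{thm:inj}, straightening is a bijection $Q_b(\D)\to ML_b(\D)$ with the stated bounds. It commutes with $\Mob$, so $q$ is $\Gamma$-invariant exactly when $\mu_q$ is.

Suppose that $q_n\to q$ in norm, or that $\mu_{q_n}\to\mu_q$ in the uniform weak* topology. In both cases $\|q_n\|$ is bounded. Given $A_n\in\Mob$, every subsequence has a further subsequence along which $A_n^*q_n\to p$ and $A_n^*q\to p'$. Then $A_n^*(\mu_{q_n}-\mu_q)\to\mu_p-\mu_{p'}$ by Corollary \ref{cor:cont}. Norm convergence says that $p=p'$ for all such choices. Uniform weak* convergence says that $\mu_p=\mu_{p'}$ for all such choices. These are equivalent by Theorem \ref{thm:inj}.
\end{proof}

\section{Realizations of pairs}

\subsection{Necessity of the conditions}
Let $q\in Q_b(\D)$ be non-zero.

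\begin{lem}\label{lem:strip}
Let $\beta$ be a closed vertical arc without zeros. Suppose that two rays of trajectories start at the endpoints $x_0,x_1$ of $\beta$ and end at the same point $\xi\in S^1$. Then both rays have infinite $q$-length.
\end{lem}

\begin{proof}
The rays and $\beta$ bound a Jordan domain $\Omega$ that touches $S^1$ only at $\xi$. By Theorem \ref{thm:ends} no trajectory is contained in $\Omega$, so almost every trajectory meeting $\Omega$ crosses $\beta$. Hence $h_q(x_0,\cdot)+h_q(x_1,\cdot)$ is equal on $\Omega$ to the length $a$ of $\beta$. Both terms are subharmonic, so $u=h_q(x_0,\cdot)$ is harmonic and bounded on $\Omega$. It equals $0$ and $a$ on the two rays, and its normal derivative vanishes on $\beta$.

Let $Z$ map $\Omega$ conformally onto a horizontal half-strip, with $x_0,x_1,\xi$ going to $0,ia,\infty$. Reflection in the short side and the maximum principle for bounded functions give $u=\im Z$. Thus $q=dZ^2$ on $\Omega$.
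\end{proof}

\begin{lem}\label{lem:cross}
A horizontal and a vertical trajectory meet if and only if their geodesics cross.
\end{lem}

\begin{proof}
If the geodesics cross, the trajectories must meet. Conversely, if they meet, they do so once and transversely, so we only have to exclude a common endpoint $\xi$. In that case a horizontal ray $r$ and a vertical ray $r'$ bound a Jordan domain touching $S^1$ only at $\xi$. Every horizontal trajectory crossing $r'$ has a ray trapped in this domain, and so ends at $\xi$. By Lemma \ref{lem:strip}, $r$ has infinite length. Every vertical trajectory crossing $r$ ends at $\xi$ for the same reason. Hence $\nu_q(E_\xi)=\infty$, contrary to \eqref{eq:fan}.
\end{proof}

\begin{thm}\label{thm:necessary}
The pair $(\mu_q,\nu_q)$ fills and satisfies the end condition. Moreover $C^{-1}\|q\|^{1/2}\le\gr(\mu_q,\nu_q)\le4\|q\|^{1/2}$.
\end{thm}

\begin{proof}
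Suppose that a geodesic $\gamma$ has zero intersection number with both laminations. By Lemma \ref{lem:cross}, no trajectory of either kind straightens to $\gamma$, and almost all trajectories of both kinds through a given flat rectangle straighten to geodesics on one side of $\gamma$. The complement of the zeros is connected, so this side does not depend on the rectangle. Let $I$ be its closed boundary arc. The family $\{U:I(U)\subset I\}$ is then complete, both for $q$ and for $-q$. Let $w,w'$ be the two associated functions, which are finite by \eqref{eq:tight}. In a flat rectangle,
$$w^2+w'^2=(c+|t-t_0|)^2+(c'+|s-s_0|)^2=\max_{1\le j\le4}|\zeta-\zeta_j|^2,$$
where the $\zeta_j$ are the points $(s_0\pm c')+i(t_0\pm c)$. So $\log(w^2+w'^2)$ is subharmonic, and is not identically $-\infty$ on any open set. By \eqref{eq:tight}, it is bounded above on the half-plane $\{\omega(\cdot,I)<1/2\}$ and tends to $-\infty$ along $S^1\setminus I$. This contradicts the two-constants theorem. Hence the pair fills.

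If $\mu_q(E_\xi)>0$, then two trajectories ending at $\xi$ meet a common vertical arc without zeros. Let $\ell$ be one of them. By Lemma \ref{lem:strip}, the vertical trajectories through a ray of $\ell$ towards $\xi$ have infinite measure. By Lemma \ref{lem:cross} their geodesics cross $g(\ell)$, and they do so in monotone order. They therefore all cross a ray of $g(\ell)$ ending at $\xi$. The same applies to $-q$, which proves the end condition.

If $\gr(\mu_q,\nu_q)>a$, then Lemma \ref{lem:cross} and (T3) give a flat square of side $a$. The Schwarz lemma for its inscribed disk gives $\|q\|^{1/2}\ge a/4$. Conversely, normalize so that $\rho^{-2}|\varphi|\ge\|q\|/2$ at $0$. By the Cauchy estimates, $|\varphi/\varphi(0)-1|<1/2$ on a disk of universal radius. A natural parameter is univalent on this disk, and its image contains a square of side $C^{-1}\|q\|^{1/2}$. Lemma \ref{lem:cross} gives the lower bound.
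\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:distance}]
Let $\gamma$ join $\xi$ to $\xi'$. A trajectory whose geodesic crosses $\gamma$ separates all points near $\xi$ from all points near $\xi'$. Since $d_q\ge h_{\pm q}$, Fatou's lemma bounds the lower limit from below by $\max\{i(\mu_q,\gamma),i(\nu_q,\gamma)\}>0$.
\end{proof}

\subsection{Uniqueness of the realization}
With Lemma \ref{lem:cross} in hand, we can follow the idea of \cite[\S6.1]{SS}.

\begin{prop}\label{prop:unique}
Let $q,q'\in Q_b(\D)$ be non-zero. If an orientation preserving homeomorphism $\phi$ of $S^1$ takes $(\mu_q,\nu_q)$ to $(\mu_{q'},\nu_{q'})$, then $\phi\in\Mob$ and $\phi^*q'=q$.
\end{prop}

\begin{proof}
Match the horizontal trajectories $\ell\mapsto\ell'$ and the vertical ones $k\mapsto k'$ by Lemma \ref{lem:match}. If four matched trajectories bound a flat rectangle for $q$, then by Lemma \ref{lem:cross} and (T3) their partners bound one for $q'$. The matchings preserve order and measure. So the rectangles have the same dimensions, and the almost everywhere defined map $\ell\cap k\mapsto\ell'\cap k'$ agrees with an isometry between them. These isometries patch together to a local isometry $A$ between the complements of the zero sets. Exchanging $q$ and $q'$ gives its inverse. By removability of isolated singularities, $A$ is a conformal or anticonformal automorphism of $\D$.

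For almost every horizontal or vertical side we have $A(U)=U'$, so $\phi^{-1}A$ preserves the arc $I(U)$. Since the pair fills, any two points of $S^1$ are separated by such an arc. Hence $A=\phi$ on $S^1$. In particular $A$ is conformal, and $A^*q'=q$.
\end{proof}

\subsection{Sufficiency of the conditions}
Call a homeomorphism of $S^1$ \emph{normalized} if it preserves orientation and fixes $1$, $i$ and $-1$.

\begin{lem}\label{lem:collapse}
Let $\phi_n$ be normalized homeomorphisms. Suppose that $(\mu_n,\nu_n)$ converges to a filling pair $(\mu,\nu)$, and that $(\phi_n)_*(\mu_n,\nu_n)$ converges to a pair $(\mu',\nu')$ satisfying the end condition. Then the maps $\phi_n^{-1}$ are equicontinuous.
\end{lem}

\begin{proof}
Suppose not, and lift to the angular coordinate. By Helly's theorem, a subsequence of $\phi_n$ converges pointwise to a monotone map $\phi$ that takes a constant value $\xi$ on some interval. Let $(a,b)$ be the interior of $\phi^{-1}(\xi)$. The normalization gives $b-a<2\pi$.

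By the filling property, one of the laminations, say $\mu$, has positive intersection number with the geodesic from $a$ to $b$. So $\mu(K\times K')>0$ for some open arcs $K\Subset(a,b)$ and $K'\Subset(b,a+2\pi)$. The arcs $\phi_n(K)$ shrink to $\xi$, while the arcs $\phi_n(K')$ stay away from $\xi$. Hence $\mu'(E_\xi)>0$.

Take a compact box $B=[a_-,a_+]\times[b_-,b_+]$ with $a_-<a<a_+<b_-<b<b_+$. Choose a short arc $(\xi_-,\xi_+)$ with $\phi(a_-)<\xi_-<\xi<\xi_+<\phi(b_+)$, and put $O=(\xi_-,\xi)\times(\xi,\xi_+)$. Every compact subset of $O$ lies in $\phi_n(B)$ for large $n$. Thus
$$\nu'(O)\le\limsup\nu_n(B)\le\nu(B)<\infty.$$
By \eqref{eq:end}, this contradicts the end condition.
\end{proof}

\begin{prop}\label{prop:compact}
Let $q_n\in Q_b(\D)$ be norm-bounded and let $\phi_n$ be normalized. Suppose that $\phi_n^*(\mu_{q_n},\nu_{q_n})$ converges to a filling pair $(\mu,\nu)$ satisfying the end condition. Then, along a subsequence, $q_n\to q\ne0$ and $\phi_n$ converges uniformly to a homeomorphism $\phi$ with $\phi_*(\mu,\nu)=(\mu_q,\nu_q)$.
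\end{prop}

\begin{proof}
Pass to a subsequence with $q_n\to q$. By Corollary \ref{cor:cont}, $(\mu_{q_n},\nu_{q_n})\to(\mu_q,\nu_q)$. This limit satisfies the end condition, vacuously if $q=0$. So the maps $\phi_n^{-1}$ are equicontinuous by Lemma \ref{lem:collapse}. Consequently the $\phi_n$ map each compact subset of $\G$ into a fixed compact set. Since $\mu+\nu\ne0$, it follows that $q\neq0$. Now $(\mu_q,\nu_q)$ fills by Theorem \ref{thm:necessary}, and Lemma \ref{lem:collapse} applied to $\phi_n^{-1}$ shows that the $\phi_n$ are equicontinuous as well. The Arzel\`a--Ascoli theorem completes the proof.
\end{proof}

We produce approximate solutions by gluing finitely many rectangles. This is Thurston's construction \cite{Thu88}, and a finite case of the constructions in \cite{Gui} and \cite[\S4]{SS}.

\begin{lem}\label{lem:squares}
If $(\mu,\nu)$ fills and has finite grid size, then there are norm-bounded $q_n\in Q_b(\D)$ and normalized $\phi_n$ with $\phi_n^*(\mu_{q_n},\nu_{q_n})\to(\mu,\nu)$.
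\end{lem}

\begin{proof}
Take $\mu_n,\nu_n$ from Lemma \ref{lem:discrete}. Suppose that every leaf in a non-empty set $\mathcal A_0$ of leaves of $\mu_n$ crosses every leaf in a non-empty set $\mathcal B_0$ of leaves of $\nu_n$. Let $\mathcal A$ consist of the leaves of $\mu$ crossing all of $\mathcal B_0$, and let $\mathcal B$ consist of the leaves of $\nu$ crossing all of $\mathcal A$. These sets are convex and contain $\mathcal A_0$ and $\mathcal B_0$. Hence $\gr(\mu_n,\nu_n)\le\gr(\mu,\nu)+1/n$. A filling pair has no common leaf, so we may separate all endpoints without affecting this bound or the convergence.

Next cover $S^1$ by an even number of short closed arcs, such that consecutive arcs overlap and all others are disjoint. Assign them alternately to $\mu_n$ and $\nu_n$. We arrange that each endpoint of an existing leaf lies in exactly one arc, is interior to it, and is the only such endpoint in it, and that this arc is assigned to the other lamination. Add the geodesic spanning each arc to its lamination, with total added weight less than $1/n$. Then $\mu_n$ and $\nu_n$ are still laminations, with grid size at most $\gr(\mu,\nu)+2/n$. Every complementary region of their union now meets $S^1$ in at most one arc.

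Choose a vertex in each complementary region, on $S^1$ if the region meets $S^1$. Join the vertices of adjacent regions, along $S^1$ if their common edge ends there. This divides $\overline\D$ into quadrilaterals, one around each crossing. At a crossing of a leaf of $\mu_n$ of weight $a$ with a leaf of $\nu_n$ of weight $b$, make the quadrilateral a Euclidean rectangle of height $a$ and width $b$, traversed horizontally by the first leaf. An interior vertex corresponds to a polygon with $2k\ge4$ sides, and has cone angle $k\pi$. So $d\zeta^2$ defines a holomorphic differential of finite area on a compact polygonal disk. Uniformizing gives $q_n\in Q_b(\D)$.

The rectangles along a leaf form a band of trajectories, whose transverse measure is the weight of the leaf. The band joins the two boundary edges corresponding to the endpoints of the leaf. Trajectories in two bands meet only if the leaves cross. Therefore $\gr(\mu_{q_n},\nu_{q_n})\le\gr(\mu_n,\nu_n)$, and $\|q_n\|$ is bounded by Theorem \ref{thm:necessary}. Choose $\phi_n^{-1}$ to map each boundary edge, except for a small fraction of its length, into a small neighborhood of the corresponding endpoint. Then $\phi_n^*(\mu_{q_n},\nu_{q_n})$ is as close to $(\mu_n,\nu_n)$ as we wish. Changing the uniformization normalizes $\phi_n$.
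\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pairs}]
Necessity and the estimate are Theorem \ref{thm:necessary}, and uniqueness is Proposition \ref{prop:unique}. Conversely, Lemma \ref{lem:squares} and Proposition \ref{prop:compact} give a homeomorphism $\phi$ and a non-zero $q\in Q_b(\D)$ with $\phi_*(\mu,\nu)=(\mu_q,\nu_q)$. The group $\Gamma'=\phi\Gamma\phi^{-1}$ preserves $(\mu_q,\nu_q)$. By Proposition \ref{prop:unique}, it lies in $\Mob$ and preserves $q$. It is discrete and torsion-free because $\Gamma$ is. The Douady--Earle extension \cite{DE} of $\phi$ is a homeomorphism of $\overline\D$ conjugating $\Gamma$ to $\Gamma'$, and it descends to the required map $f:X\to\D/\Gamma'$.
\end{proof}

\section{Quasiconformal realizations}

\begin{proof}[Proof of Theorem \ref{thm:qc}]
Assume (1), with constants $R$ and $c$. The lower bound in (2), the filling property and the end condition are immediate. To bound the grid size, let $\mathcal A,\mathcal B$ be mutually crossing sets of leaves. A geodesic quadrilateral has area less than $2\pi$. By Besicovitch's inequality, its area is at least the product of the two distances between opposite sides. So in one of $\mathcal A,\mathcal B$, any two leaves are at distance less than $3$. That set is linearly ordered, and the leaves between any two of its members meet a segment of length $3$. Hence $\gr(\mu,\nu)\le2\max\{\|\mu\|,\|\nu\|\}$. Theorem \ref{thm:pairs} provides a realization $(\phi,q)$.

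Let $A_n\in\Mob$, and pass to a subsequence with $A_n^*(\mu,\nu)\to(\mu_\infty,\nu_\infty)$. The geodesics meeting a closed segment of length $NR$ form a compact set, so their $(\mu_\infty+\nu_\infty)$-measure is at least $Nc$. The geodesic containing the segment accounts for at most $\|\mu\|+\|\nu\|$. Taking $N$ large shows that the limit pair is uniformly filling. Choose $B_n\in\Mob$ so that $B_n\phi A_n$ is normalized. Proposition \ref{prop:compact}, applied to the differentials $(B_n)_*q$, shows that a subsequence of $B_n\phi A_n$ converges to a homeomorphism. It follows that the cross-ratios of the quadruples $\phi A(1,i,-1,-i)$, $A\in\Mob$, do not degenerate. Thus $\phi$ is quasisymmetric, and its Douady--Earle extension is quasiconformal \cite{DE}.

Now assume (2) and suppose that (1) fails. Then there are segments of length $n$ whose intersection numbers with $\mu$ and $\nu$ tend to zero. Let $A_n$ map the segment of length $n$ centered at $0$ on the real diameter $\gamma$ to the $n$th of these. A subsequential limit $(\mu_\infty,\nu_\infty)$ of $A_n^*(\mu,\nu)$ has zero intersection number with $\gamma$, and it is non-zero by (2). The normalized maps $B_n\phi A_n$ are uniformly quasisymmetric, so a subsequence converges to a homeomorphism. By Corollary \ref{cor:cont}, this homeomorphism takes $(\mu_\infty,\nu_\infty)$ to $(\mu_p,\nu_p)$, where $p$ is a limit of $(B_n)_*q$. Then $p\neq0$, so the pair fills by Theorem \ref{thm:necessary}. This is a contradiction.
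\end{proof}

\section{Harmonic maps and Thurston's boundary}

Let $f=f_q$, and put $\mathcal H=\rho^2(f)|f_z|^2$ and $\mathcal L=\rho^2(f)|f_{\bar z}|^2$. Then $\mathcal H\mathcal L=|\varphi|^2/16$ and $\mathcal L<\mathcal H$, so $\mathcal L\le|\varphi|/4$. The pullback of the hyperbolic metric is
\begin{equation}\label{eq:pullback}
(\im\sqrt q)^2+e\,|dz|^2,\qquad 0\le e=\mathcal H+\mathcal L-\tfrac12|\varphi|\le\mathcal H-\tfrac14|\varphi|.
\end{equation}
The next estimate is a standard use of the Bochner formula $\Delta\log\mathcal H=2(\mathcal H-\mathcal L)$; compare \cite{Wolf89,Wan}.

\begin{lem}\label{lem:bochner}
The map $f_q$ is $(4+\|q\|)^{1/2}$-Lipschitz. For $0<r<1-|z_0|$,
$$\mathcal H(z_0)\le4r^{-2}+\tfrac14\sup_{|z-z_0|<r}|\varphi|.$$
\end{lem}

\begin{proof}
Let $\sigma$ be the hyperbolic density of the disk $\{|z-z_0|<r\}$. The function $\mathcal H/\sigma^2$ has an interior maximum, where the Bochner formula gives $\mathcal H-\mathcal L\le\sigma^2$. Hence $\sup\mathcal H/\sigma^2\le1+\frac14\sup|\varphi|/\sigma^2$. Since $\sigma\ge\sigma(z_0)=2/r$, the displayed inequality follows. Taking $z_0=0$ and $r\to1$ gives $\mathcal H\le(1+\|q\|/4)\rho^2$, and this implies the Lipschitz bound.
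\end{proof}

The preimages of geodesics under $f$, with the Liouville measure, form a wall system in the sense of \S\ref{sec:walls}. Its current is $\mathbf L_q$ and its pseudo-distance is $d(f(x),f(y))$.

\begin{lem}\label{lem:harmtight}
This wall system is $(4+\|q\|)^{1/2}$-tight.
\end{lem}

\begin{proof}
Let $I$ be a non-degenerate closed arc, and let $P$ be the closed half-plane whose ideal boundary is the closure of $f(S^1\setminus I)$. If $x\in U$ and $I(U)\subset I$, then the geodesic bounding $f(U)$ meets the shortest segment from $f(x)$ to $P$. So these sides have measure at most $w(x)=d(f(x),P)$. The function $w$ is subharmonic because $f$ is harmonic and $P$ is convex. It is $(4+\|q\|)^{1/2}$-Lipschitz, and it vanishes near $S^1\setminus I$ because $f$ is a homeomorphism of $\overline\D$. Apply Lemma \ref{lem:barrier}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:wolf}]
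Write $q_n=\lambda_n^2p_n$ with $\|p_n\|=1$ and $\lambda_n\to\infty$. We must show that $A_n^*(\lambda_n^{-1}\mathbf L_{q_n}-\mu_{p_n})\to0$ for all $A_n\in\Mob$. Since $A^*\mathbf L_q=\mathbf L_{A^*q}$, we may work in $Q_b(\D)$ and absorb $A_n$ into $q_n$. We may also assume that $p_n\to p_\infty$ locally uniformly.

Let $e_n$ be the function in \eqref{eq:pullback} for $q_n$. By Lemma \ref{lem:bochner}, letting first $n\to\infty$ and then $r\to0$, we have $e_n/\lambda_n^2\to0$ locally uniformly. Put $\delta_n(x,y)=\lambda_n^{-1}d(f_{q_n}(x),f_{q_n}(y))$. Since $f_{q_n}$ is a diffeomorphism, $\delta_n$ is the length distance of the metric
$$(\im\sqrt{p_n})^2+\lambda_n^{-2}e_n|dz|^2.$$
By Lemma \ref{lem:tree}, $\delta_n\ge h_{p_n}$ and $\limsup\delta_n\le h_{p_\infty}$. So $\delta_n\to h_{p_\infty}$ by Proposition \ref{prop:heights}. After dividing their measures by $\lambda_n$, the wall systems of Lemma \ref{lem:harmtight} are $2$-tight for large $n$. Proposition \ref{prop:walls} gives $\lambda_n^{-1}\mathbf L_{q_n}\to\mu_{p_\infty}$, while $\mu_{p_n}\to\mu_{p_\infty}$ by Corollary \ref{cor:cont}. This proves the first assertion.

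If $\lambda_n\to\infty$ and $p_n\to p$ in norm, then the first assertion and Theorem \ref{thm:main} show that $[f_{q_n}]$ tends to $[\mu_p]$. Conversely, suppose that $\epsilon_n\mathbf L_{q_n}\to\mu_p$ in the uniform weak* topology, with $\epsilon_n\to0$. If a subsequence of $\|q_n\|$ were bounded, the currents $\mathbf L_{q_n}$ would be locally bounded along it, by \eqref{eq:box} and the two lemmas above. The limit would then be zero. So $\lambda_n\to\infty$, and
$$\epsilon_n\lambda_n\big(\mu_{p_n}+o(1)\big)\to\mu_p$$
in the uniform weak* topology. By Theorem \ref{thm:norms}, the numbers $\epsilon_n\lambda_n$ stay between positive constants. Along a subsequence on which they converge to $c$, Theorem \ref{thm:main} gives $p_n\to c^{-2}p$ in norm, and $\|p_n\|=\|p\|$ forces $c=1$. Hence $p_n\to p$ in norm. Finally, by Theorem \ref{thm:main}, every point of Thurston's boundary equals $[\mu_p]$ for exactly one $p\in Q_b(X)$ of norm one.
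\end{proof}

\end{document}
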